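\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\Lor}{\mathbf{Lor}}
\newcommand{\Mtd}{\mathbf{Mtd}^\circ}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Rigid categories over matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study rigid categories of polynomials with non-negative coefficients
that are closed under limits. If all supports in such a category are
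matroids, we show that its polynomials satisfy log-concavity and
concentration inequalities with universal constants. This gives a
complexity dichotomy for every finite family of homogeneous vertex
weights that includes the vertices for bipartite matching. If the
category generated by the family lies over matroids, partition functions
on $n$ vertices can be approximated within $(1+\varepsilon)^n$ in
randomized polynomial time. Otherwise, approximation within $c^n$ is
NP-hard for some $c>1$. We also answer a question of Purbhoo by proving a
converse to the symbol theorem for Lorentzian polynomials. These form a
maximal category of our kind, but not the only one.
\end{abstract}

\section{Introduction}

\subsection{Tensors}

Many counting problems are sums over the orientations of a graph, in
which each vertex has a prescribed in-degree and assigns a weight to its
set of incoming edges. Examples include the permanent, the six-vertex
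model, and the number of common bases of two matroids. We record the
weights at a vertex as a polynomial.

For a finite set $E$ and $X\subseteq E$, write $z^X=\prod_{i\in X}z_i$,
and let $1_X\in\RR^E$ be the indicator vector. Let $e_k(E)$ be the
elementary symmetric polynomial, which is zero unless $0\le k\le|E|$.
We identify a matroid with its set of bases and, as in \cite{Pur}, allow
this set to be empty.

\begin{definition}
A \defn{tensor} on $E$ is a homogeneous polynomial
$f=\sum_{X\subseteq E}f_Xz^X$ with all $f_X\ge0$. The elements of $E$ are
its \defn{points}. Its \defn{support} is $\{X\mid f_X>0\}$, and its
\defn{polytope} is the convex hull of the corresponding vectors $1_X$.
\defn{Gluing} distinct points $i,j$ produces the tensor on $E-i-j$ with
coefficients $f_{X+i}+f_{X+j}$. The \defn{white} and \defn{black} tensors
are $z_1+z_2+z_3$ and $z_1z_2+z_1z_3+z_2z_3$.
\end{definition}

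\begin{definition}
A \defn{network} over a set of tensors $\calF$ consists of $n$ copies of
members of $\calF$ on disjoint sets (the \defn{vertices}), a positive
rational weight for each point, and a collection of disjoint pairs of
points (the \defn{edges}). Its \defn{value} is obtained by multiplying the
vertices, scaling each variable by its weight, and gluing every edge. If
every point lies in an edge, the value is a number $Z$, called the
\defn{partition function}.
\end{definition}

For instance, networks of white and black tensors count weighted perfect
matchings in bipartite graphs.

\subsection{Composition and limits}

Purbhoo \cite{Pur} introduced a rigid monoidal category $\Mtd$, whose
morphisms are matroids and whose composition is gluing of supports.
Using the Borcea--Br\"and\'en classification \cite{BB}, he constructed a
functor to $\Mtd$ from a category of stability preservers, and he asked
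whether there is an analogue for Lorentzian polynomials. We consider all
categories of this sort at once.

\begin{definition}
A \defn{closed class} is a class of tensors that contains the white and
black tensors, and is closed under:
\begin{enumerate}[(1)]
\item relabelling, products of tensors on disjoint sets, and gluing;
\item multiplying a tensor, or one variable, by a positive constant;
\item limits of tensors on a fixed set.
\end{enumerate}
It is \defn{matroidal} if the support of each member is a matroid. We
write $\langle\calF\rangle$ for the smallest closed class containing
$\calF$.
\end{definition}

A matroidal closed class is the class of morphisms of a rigid category,
and support is a functor from it to $\Mtd$. Condition (3) is essential:
the class of all tensors with matroid support satisfies (1) and (2), and
puts no restriction on the non-zero coefficients. Once limits are
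included, the exchange axiom forces inequalities.

\begin{theorem}\label{thm:ineq}
Let $f$ be a non-zero tensor on $E\neq\emptyset$ that belongs to a
matroidal closed class.
\begin{enumerate}[(i)]
\item For $A\subseteq E$, the sequence $a_k=\sum_{|X\cap A|=k}f_X$ has no
internal zeros, and
\[
a_k^2\ \ge\ \Big(1+\frac1{|E|}\Big)a_{k-1}a_{k+1}\,.
\]
\item If $X$ is chosen with probability proportional to $f_X$, then for
all $u\in\RR^E$,
\[
\Var(u\cdot1_X)\le2\|u\|^2\,.
\]
\end{enumerate}
\end{theorem}

Our main theorem says that the same condition determines which
partition functions can be approximated.

\begin{theorem}\label{thm:main}
Let $\calF$ be a finite set of tensors with rational coefficients,
containing the white and black tensors.
\begin{enumerate}[(i)]
\item If $\langle\calF\rangle$ is matroidal, then for every
$\varepsilon>0$ there is a randomized polynomial-time algorithm that, with
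probability at least $3/4$, approximates the partition function of a
network over $\calF$ within a factor $(1+\varepsilon)^n$.
\item Otherwise, there is a constant $c>1$ such that approximating it
within a factor $c^n$ is NP-hard.
\end{enumerate}
\end{theorem}

In other words, the free energy $\frac1n\log Z$ can be found to any fixed
precision exactly in the matroidal case, unless $\mathrm{NP}=\mathrm{RP}$.
The weights of the network are part of the input, written in binary.

Lorentzian polynomials have a precise place in this picture. Let $\Lor$ be
the class of Lorentzian tensors, and let
\[
\pi=x_1x_2x_3+\tfrac12(x_1x_2+x_1x_3+x_2x_3)(y_1+y_2)+(x_1+x_2+x_3)y_1y_2\,.
\]
Operators and their symbols are defined in Section~\ref{sec:mor}.

\begin{theorem}\label{thm:lor}\leavevmode
\begin{enumerate}[(i)]
\item An operator has a Lorentzian symbol if and only if its
$\RR[s,t]$-linear extension to two additional variables preserves
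Lorentzian polynomials.
\item $\Lor$ is a matroidal closed class, and every matroid is the support
of one of its members.
\item A closed class containing $\pi$ is matroidal if and only if it is
contained in $\Lor$. In particular, $\Lor$ is a maximal matroidal closed
class.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) answer Purbhoo's question. The forward implication in
(i), and the ingredients of (ii), are due to Br\"and\'en and Huh \cite{BH}.
Ross, S\"uss and Wannerer \cite{RSW} characterized the preservers among
differential operators with constant coefficients.

Several cases of Theorem~\ref{thm:main} were known, some in a stronger
form. There is a fully polynomial randomized approximation scheme (FPRAS)
for the permanent \cite{JSV} and, by recent work, for common bases of two
matroids \cite{CL,OAI}. Cai, Liu and Lu \cite{CLL} proved that the
six-vertex model is hard in its ordered phases, and our proof of (ii) is a
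reduction of the same kind as theirs. Feder \cite{Fed} showed that a
failure of the exchange axiom allows variables to be copied. Classes
closed under gadgets and limits appear in \cite{BG,BDGJM}. What is new in
(i) is that no stability, Hessian condition or system of canonical paths
is assumed. This is why it meets (ii) exactly. We do not know whether every
matroidal family has an FPRAS, nor whether the criterion is decidable in
general. It is explicit when $\pi\in\calF$, and when all members of $\calF$
have degree at most two.

\subsection{Outline}

Section~\ref{sec:mor} lists the basic constructions, and reduces the
matroidal condition to a triangle inequality. In Section~\ref{sec:lor} we
prove Theorem~\ref{thm:lor}, and give matroidal classes that are not
Lorentzian. Theorem~\ref{thm:ineq} is proved in Sections~\ref{sec:lc}
and~\ref{sec:var}, and Theorem~\ref{thm:main} in Sections~\ref{sec:hard}
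and~\ref{sec:alg}. These four sections do not depend on
Section~\ref{sec:lor}.

\section{Tensors as morphisms}\label{sec:mor}

\begin{definition}
An \defn{operator} from $A$ to $B$ is a linear map $\phi$ from real
multiaffine polynomials in $(z_a)_{a\in A}$ to those in $(z_b)_{b\in B}$,
which shifts degrees by a constant. Its \defn{symbol} is the homogeneous
polynomial
\[
S(\phi)=\sum_{X\subseteq A}z^{A\setminus X}\phi(z^X)
\]
on $A\sqcup B$. We say that $\phi$ belongs to a class if its symbol does.
\end{definition}

Applying $\phi$ to the $A$-variables of a tensor is the same as multiplying
by $S(\phi)$ and gluing the two copies of $A$. Hence a closed class $\calC$
is preserved by its operators, and these are closed under composition.
The following examples apply to every closed class.

\begin{example}\label{ex:face}
Gluing two points of the white or black tensor gives a multiple of $1$ or
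of $z$, on a single point. By gluing these to $f\in\calC$ we obtain
$\partial_if$ and $f|_{z_i=0}$. In particular $z_1+z_2\in\calC$. This is the
symbol of the identity, and also of the evaluation and coevaluation
morphisms, so the operators in $\calC$ form a rigid category.

Next, scale each $z_i$ by $t^{w_i}$, normalize, and let $t\to\infty$. This
shows that the restriction of $f$ to any face of its polytope is in
$\calC$.
\end{example}

\begin{example}\label{ex:per}
For a non-negative $A\times B$ matrix $M$, the \defn{permanent operator}
\[
z^X\mapsto\sum_{|Y|=|X|}\operatorname{per}(M[X,Y])\,z^Y
\]
is in $\calC$. Indeed, it first substitutes $z_a\mapsto\sum_bM_{ab}z_{ab}$,
and then substitutes $z_{ab}\mapsto z_b$, discarding terms that are not
multiaffine. The symbol of the first step is a product of linear forms,
which come from trees of white tensors. That of the second is a product of
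tensors $e_{|E|-1}(E)$, which come from trees of black tensors. Applying
an all-ones matrix to a monomial shows that every $e_k(E)$ is in $\calC$.
\end{example}

\begin{example}\label{ex:four}
The \defn{sides} of a quadratic tensor $f$ on $\{1,2,3,4\}$ are
\[
a=\sqrt{f_{12}f_{34}}\,,\qquad b=\sqrt{f_{13}f_{24}}\,,\qquad
c=\sqrt{f_{14}f_{23}}\,.
\]
Relabelling permutes them arbitrarily. Scaling $z_1,z_2$ by $t$ and
$z_3,z_4$ by $t^{-1}$ changes only $f_{12}$ and $f_{34}$, and similarly for
the other two partitions. Therefore
\[
q_{a,b,c}=a(z_1z_2+z_3z_4)+b(z_1z_3+z_2z_4)+c(z_1z_4+z_2z_3)
\]
is a limit of rescalings of $f$, and is itself a rescaling if $abc>0$. Up to
relabelling, $q_{a,b,c}$ is the symbol of the operator
\begin{equation}\label{eq:six}
1\mapsto a\,,\quad z_1\mapsto bz_1+cz_2\,,\quad z_2\mapsto cz_1+bz_2\,,\quad
z_1z_2\mapsto az_1z_2\,.
\end{equation}
The symbol of a $2\times2$ permanent operator has squared sides
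$M_{11}M_{22}$, $M_{12}M_{21}$ and their sum. Hence $q_{a,b,c}\in\calC$
whenever $a,b,c$ are the sides of a right triangle.
\end{example}

\begin{proposition}\label{prop:four}
For a closed class $\calC$, the following are equivalent:
\begin{enumerate}[(a)]
\item $\calC$ is matroidal;
\item $z_1z_2+z_3z_4\notin\calC$;
\item the sides of every quadratic tensor on four points in $\calC$ satisfy
the (weak) triangle inequalities.
\end{enumerate}
\end{proposition}

\begin{proof}
Each of (a) and (c) clearly implies (b).

Suppose the support of $f\in\calC$ is not a matroid. By the edge criterion
of \cite{GGMS}, its polytope has an edge from $1_X$ to $1_Y$ with
$|X\setminus Y|\ge2$. Restrict to this edge, rescale, and remove the points
outside $X\triangle Y$, using Example~\ref{ex:face}. We obtain
$z^{X\setminus Y}+z^{Y\setminus X}$. Gluing a point of the first monomial to
a point of the second lowers the degree by one and preserves this form.
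Repeating, we reach $z_1z_2+z_3z_4$.

If (c) fails, then $\calC$ contains an operator \eqref{eq:six} with
$a=1>b+c$. Its powers fix $1$ and $z_1z_2$, and tend to zero in degree one.
Their symbols tend to $z_1z_2+z_3z_4$.
\end{proof}

\section{Lorentzian polynomials}\label{sec:lor}

We use the following results from \cite[\S2 and Theorem 3.10]{BH}. The
zero polynomial counts as Lorentzian.
\begin{enumerate}[(L1)]
\item A tensor is Lorentzian if and only if its support is a matroid and
the Hessian of each of its quadratic partial derivatives has at most one
positive eigenvalue.
\item Lorentzian polynomials are closed under limits, products,
non-negative linear substitutions and non-negative directional
derivatives.
\item A homogeneous polynomial with non-negative coefficients is
Lorentzian if and only if it and all its partial derivatives are zero or
log-concave on the positive orthant.
\item The sum of $z^X$ over the bases of a matroid is Lorentzian.
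\end{enumerate}
The Hessian of $q_{a,b,c}$ has eigenvalues $a+b+c$, $a-b-c$, $b-a-c$ and
$c-a-b$. So, by rescaling and taking limits, a quadratic tensor on four
points is Lorentzian if and only if its sides satisfy the triangle
inequalities.

\begin{proof}[Proof of Theorem~\ref{thm:lor}]
Gluing amounts to applying $\partial_i+\partial_j$ and setting $z_i=z_j=0$.
Thus (ii) and the forward implication in (i) follow from (L1), (L2) and
(L4).

For the converse in (i), let $\phi$ be an operator from $A$ to $B$, with
symbol $f$. For all $u,v\in\RR_{\ge0}^A$ the polynomial
\[
f(su+tv,z_B)=\phi\Big(\prod_{a\in A}(z_a+u_as+v_at)\Big)
\]
is Lorentzian. Taking $v=0$ and $u=1_X$ shows that the coefficients of $f$
are non-negative. Substituting for $z_B$ shows that $f(sp+tp')$ is
Lorentzian for all positive $p,p'\in\RR^{A\sqcup B}$. Hence $f$ is zero or
log-concave on the positive orthant. Since $f$ is multiaffine,
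$\partial_if$ is the limit of $f(z+T1_{\{i\}})/T$ as $T\to\infty$. So all
partial derivatives have the same property, and (L3) applies.

We turn to (iii). The support of $\pi$ is a uniform matroid, and its
quadratic derivatives have sides $(1,\frac12,\frac12)$ or three equal sides.
So $\pi\in\Lor$. It is the symbol of $\pi_3$, where $\pi_r$ denotes the
operator from $r$ points to two points given by
\[
1\mapsto1\,,\qquad z_i\mapsto\tfrac12(y_1+y_2)\,,\qquad z_iz_j\mapsto y_1y_2\,,
\]
and zero in higher degrees. Applying $\pi_{r-1}$ to all but one point, and
then applying $\pi_3$, gives $\pi_r$.

Let $\calC$ be matroidal and contain $\pi$, so that it contains $\pi_r$ for
all $r\ge3$. If $\calC\not\subseteq\Lor$, then by (L1) it contains a quadratic
$Q$, on $r\ge3$ points, with two positive eigenvalues. Let $u$ be the
all-ones vector. As $Q(u)>0$, there is a vector $w$ that is $Q$-orthogonal
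to $u$ with $Q(w)>0$. Put $v=u+\delta w$, with $\delta>0$ so small that
$v\ge0$. Then $Q(su+tv)=\alpha s^2+\beta st+\gamma t^2$ is positive definite,
so $\beta^2<4\alpha\gamma$. Substitute $z_i\mapsto u_is_i+v_it_i$ in $Q$, and
apply $\pi_r$ to the $s_i$ and to the $t_i$. The result is
\[
\alpha z_1z_2+\tfrac\beta4(z_1+z_2)(z_3+z_4)+\gamma z_3z_4\in\calC\,,
\]
which contradicts Proposition~\ref{prop:four}(c). The converse follows from
(ii).
\end{proof}

For stable polynomials, one additional variable is enough \cite{Pur}. For
Lorentzian polynomials, zero or one gives a class with no comparably simple
description.

\begin{proposition}
It is coNP-hard to decide whether an operator, given by its non-zero
entries, preserves Lorentzian polynomials. The same holds for its extension
to one additional variable.
\end{proposition}

\begin{proof}
Let $G$ be a graph on $[r]$, let $k\ge2$, and let $A=[r]\sqcup\{p,q\}$. For a
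polynomial $f$, write $b_{ij}$ for the coefficient of $z^{A-i-j}$. Put
$w_i=b_{pi}+b_{qi}$ for $i\in[r]$, and $w=\sum w_i$. Define
\[
\phi(f)=b_{pq}z_1z_2+\frac w4(z_1+z_2)(z_3+z_4)
+\frac k{2(k-1)}\Big(\sum_{ij\in G}b_{ij}\Big)z_3z_4\,.
\]
For a tensor $f$, this is Lorentzian if and only if
\begin{equation}\label{eq:ms}
b_{pq}\sum_{ij\in G}b_{ij}\le\tfrac12\big(1-\tfrac1k\big)w^2\,.
\end{equation}
If $f$ is Lorentzian, the triangle and Cauchy--Schwarz inequalities give
\[
\sqrt{b_{pq}b_{ij}}\le\sqrt{b_{pi}b_{qj}}+\sqrt{b_{pj}b_{qi}}\le\sqrt{w_iw_j}\,.
\]
So \eqref{eq:ms} holds, by the Motzkin--Straus inequality \cite{MS}, if $G$ has
no clique of size $k+1$. If $K$ is such a clique, let $f$ be
$z^{[r]\setminus K}$ times the symbol of $\pi_{k+1}$ from $K$ to $\{p,q\}$.
This is Lorentzian and violates \eqref{eq:ms}.

Finally, $\phi$ vanishes outside one degree. Its extension therefore sends a
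homogeneous polynomial $\sum s^jf_j$ to a single term $s^j\phi(f_j)$. By (L2),
it preserves Lorentzian polynomials if and only if $\phi$ does.
\end{proof}

\begin{example}
The \defn{dual} of $f$ is $\overline f=\sum f_Xz^{E\setminus X}$. Duality
commutes with gluing and exchanges white and black, so $\overline\Lor$ is
also a maximal matroidal closed class. It differs from $\Lor$, since setting
$x_i=s$ and $y_j=t$ in $\overline\pi$ gives the positive definite form
$3s^2+3st+t^2$. Thus there is no largest matroidal closed class, and any
family containing $\pi$ and $\overline\pi$ falls under
Theorem~\ref{thm:main}(ii).
\end{example}

\begin{example}
Suppose all members of $\calF$ have degree at most two. Then
$\langle\calF\rangle$ is matroidal if and only if every restriction of a
quadratic member to four points satisfies the triangle inequalities. The
condition is necessary by Proposition~\ref{prop:four}. It implies the exchange
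axiom, which in rank two involves only four points. Then (L1) gives
$\calF\subseteq\overline\Lor$. This covers the six-vertex model with arbitrary
weights.
\end{example}

\begin{example}
Following McQuillan \cite{McQ}, call $f$ \defn{windable} if
$f_Xf_Y=\sum_Mw(X,Y,M)$ for all $X,Y$, where $M$ runs over the perfect
matchings of $X\triangle Y$, and $w\ge0$ satisfies
$w(X,Y,M)=w(X\triangle P,Y\triangle P,M)$ for $P\in M$. He showed that this
property is preserved by products and gluing. It is also preserved by
scaling, limits and duality. A quadratic is windable exactly when the
\emph{squared} sides of its four-point restrictions satisfy the triangle
inequalities. So windable tensors form a matroidal closed class.

Take two blocks of four points, and let $f_{ij}$ be $7/5$ within a block and
$1$ otherwise. Then $f$ is windable. It is not Lorentzian, because it
specializes to $\frac{42}5s^2+16st+\frac{42}5t^2$. Hence
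$\langle f,\overline f\rangle$ is matroidal, but lies in neither $\Lor$ nor
$\overline\Lor$.
\end{example}

\section{Log-concavity}\label{sec:lc}

In this section and the next, $\calC$ is a matroidal closed class. We first
prove Theorem~\ref{thm:ineq}(i) with a worse constant, and then improve the
constant by the tensor power trick. Let $f\in\calC$ have degree $d$, and put
$B=E\setminus A$.

\begin{lemma}\label{lem:weak}
For all $k$, we have $a_{k-1}a_{k+1}\le4a_k^2$.
\end{lemma}

\begin{proof}
Apply to the $A$-variables of $f$ the operator
$z^Y\mapsto e_{|Y|-k+1}(\{1,2\})$, and to the $B$-variables the operator
$z^Y\mapsto e_{|Y|-d+k+1}(\{3,4\})$. Their symbols are elementary symmetric
polynomials, so the result
\[
a_{k+1}z_1z_2+a_k(z_1+z_2)(z_3+z_4)+a_{k-1}z_3z_4
\]
is in $\calC$. Now use Proposition~\ref{prop:four}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}(i)]
There are no internal zeros, because any two bases of a matroid are connected
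by exchanges. Assume $a_{k-1}a_{k+1}>0$. Put $c=|B|-d$ and $c^+=\max(c,0)$.

Let $\phi$ be the operator from $B$ to $A$ with symbol $f$. It sends
$e_{j+c}(B)$ to a polynomial of degree $j$ whose coefficients sum to $a_j$.
Let $\psi$ be the operator from $A$ to $B$ given by
\[
z^Y\mapsto(|Y|+c^+)!\;e_{|Y|+c}(B)\,.
\]
This is in $\calC$. If $c\ge0$, it multiplies by $c$ new variables and applies
an all-ones permanent operator. If $c<0$, it applies an all-ones permanent
operator into $B$ together with $-c$ new points, and differentiates at these
points.

The composite $\tau$ of $\phi$ and $\psi$ has eigenvector $e_{j+c}(B)$, with
eigenvalue $\rho_j=(j+c^+)!\,a_j$. In the symbol of $\tau^N$, the terms with
$j+c$ points in the codomain therefore have total weight
$\binom{|B|}{j+c}\rho_j^N$. Apply Lemma~\ref{lem:weak} to this symbol, take
$N$th roots, and let $N\to\infty$. We obtain $\rho_{k-1}\rho_{k+1}\le\rho_k^2$,
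that is,
\[
a_k^2\ge\Big(1+\frac1{k+c^+}\Big)a_{k-1}a_{k+1}\,.
\]
Finally, $k+c^+\le\max(|A|,|B|)\le|E|$.
\end{proof}

\section{Variance}\label{sec:var}

To prove Theorem~\ref{thm:ineq}(ii), we couple many copies of $f$. A large
variance would make the coupled system split into two phases, which part (i)
forbids. The function $\Phi$ below resembles the Bethe free energy of the
permanent, whose convexity was proved by Vontobel \cite{Von}.

Let $P$ be the polytope of $f$, and let $p^0$ and $C$ be the mean and
covariance matrix of $1_X$. After removing points that lie in every basis or
in none, we may assume $0<p_i^0<1$ for all $i$. For $p\in P$ let
\[
H(p)=\max_\nu\sum_X\nu_X\log(f_X/\nu_X)\,,
\]
where $\nu$ runs over the distributions on the support with mean $p$. The
function $H$ is continuous on $P$. Moreover, $-H$ is the Legendre transform of
$h\mapsto\log f(e^h)$, which has gradient $p^0$ and Hessian $C$ at $0$. Hence
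\begin{equation}\label{eq:hess}
\frac{d^2}{dt^2}H(p^0+tCu)\Big|_{t=0}=-u^TCu\,.
\end{equation}
Put $\ell(x)=x\log x$, and
\[
G(p,r,a)=\ell(p)-\ell(p-a)+\ell(r)-\ell(r-a)-\ell(a)-a\,.
\]
On the polytope
$K=\{(p,q,a)\in P\times P\times\RR^E\mid0\le a_i\le\min(p_i,1-q_i)\}$, define
\[
\Phi(p,q,a)=H(p)+H(q)+\sum_{i\in E}G(p_i,1-q_i,a_i)\,.
\]

\begin{lemma}\label{lem:unique}
For every linear function $L$, the function $\Phi+L$ has a unique maximizer
on $K$.
\end{lemma}

\begin{proof}
Write $L=\sum_i(\lambda_ip_i+\mu_iq_i+a_i\log\beta_i)$, and let $M$ be the
maximum. Multiply $N$ ``left'' copies of $f$, with $z_i$ scaled by
$e^{\lambda_i}$, and $N$ ``right'' copies, with $z_i$ scaled by $e^{\mu_i}$.
For each $i\in E$, apply to its $2N$ copies the permanent operator of
\[
\begin{pmatrix}I&\beta_iJ/N\\0&I\end{pmatrix},
\]
where $J$ is the all-ones matrix. This replaces $k$ left variables of a
monomial by $k$ right variables absent from it, in all ways, with weight
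$k!\,(\beta_i/N)^k$. Call the result $g_N\in\calC$.

Group the terms of $g_N$ by the empirical distributions $\nu,\nu'$ of the bases
chosen on the two sides, and by the numbers $Na_i$ of replacements. There are
polynomially many groups. If $\nu,\nu'$ have means $p,q$, the $i$th operator
contributes
\[
\binom{Np_i}{Na_i}\binom{N(1-q_i)}{Na_i}(Na_i)!\,(\beta_i/N)^{Na_i}\,.
\]
By Stirling's formula, a group has weight at most
$\exp(N(\Phi+L)(p,q,a)+O(\log N))$. Conversely, every maximizer is approached by
groups of weight $\exp(NM-o(N))$. The total weight of $g_N$ is therefore
$\exp(NM+o(N))$.

Let $b_k$ be the weight of the terms of $g_N$ containing $k$ left copies of a
fixed point $i$, so that $k=N(p_i-a_i)$. If two maximizers had different values
of $p_i-a_i$, there would be indices $k_0,k_1$, a distance $\Omega(N)$ apart,
with $b_{k_0},b_{k_1}\ge\exp(NM-o(N))$. By Theorem~\ref{thm:ineq}(i), the second
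differences of $\log b_k$ are at most $-\log(1+1/(2N|E|))$. Midway between $k_0$
and $k_1$ we would then have $b_k\ge\exp(NM+\Omega(N))$, which exceeds the total
weight. So all maximizers have the same $p-a$. Counting right copies shows that
they also have the same $q+a$.

For fixed $p$ and $q$, maximizing over $a_i$ gives
\[
a_i=\beta_i(p_i-a_i)(1-q_i-a_i)\,,
\]
which also holds when $\min(p_i,1-q_i)=0$. Thus $p-a$ and $q+a$ determine $a$,
and hence $p$ and $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}(ii)]
Let $\widehat\Phi$ be the concave envelope of $\Phi$. At a point $x$ in the
relative interior of $K$, choose a linear $L$ such that $x$ maximizes
$\widehat\Phi+L$. Write $x=\sum t_jx_j$ as a convex combination with $t_j>0$ and
$\widehat\Phi(x)=\sum t_j\Phi(x_j)$. Every $x_j$ maximizes $\Phi+L$, so by
Lemma~\ref{lem:unique} they all equal $x$. Hence $\Phi=\widehat\Phi$, and $\Phi$
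is concave, on the relative interior.

Choose $0<a_i<\min(p^0_i,1-p_i^0)$, put $w=Cu$, and restrict $\Phi$ to the line
$(p^0+tw,\ p^0-tw,\ a+tw)$. Both $p-a$ and $1-q-a$ are constant along it. By
concavity and \eqref{eq:hess},
\[
-2u^TCu+\sum_iw_i^2\Big(\frac1{p_i^0}+\frac1{1-p_i^0}-\frac1{a_i}\Big)\le0\,.
\]
As $a_i$ increases to $\min(p_i^0,1-p_i^0)$, the expression in parentheses
tends to $1/\max(p_i^0,1-p_i^0)\ge1$. Therefore $\|Cu\|^2\le2u^TCu$ for all $u$,
and every eigenvalue of $C$ is at most $2$.
\end{proof}

\section{Hardness}\label{sec:hard}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Products, gluing and scaling are continuous. So every non-zero member of
$\langle\calF\rangle$ is a limit of rational multiples of values of networks
over $\calF$. By Proposition~\ref{prop:four}, $\langle\calF\rangle$ contains
$z_1z_2+z_3z_4$. Gluing two copies along one edge gives $x_1x_2x_3+y_1y_2y_3$.
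Fix $\lambda>1$. By Example~\ref{ex:four}, the class also contains
$q_{a,1/\lambda,1}$ with $a=\sqrt{1-\lambda^{-2}}$. Approximating $3/4$ times
these tensors, we find rational multiples $g,g'$ of network values such that:
\begin{itemize}
\item in $g$, the coefficients of $x_1x_2x_3$ and $y_1y_2y_3$ lie in
$[\frac12,1]$, and all others are at most $\lambda^{-3}$;
\item in $g'$, all coefficients are at most $1$, those of $z_1z_4$ and $z_2z_3$
are at least $\frac12$, and those of $z_1z_3$ and $z_2z_4$ lie in
$[\frac1{2\lambda},\frac1\lambda]$.
\end{itemize}

Given a cubic graph on $r$ vertices, place $g$ at each vertex and $g'$ at each
edge. Glue the points $1,2$ of an edge to a pair $x_i,y_i$ at one end, and the
points $3,4$ to a pair $x_j,y_j$ at the other. Let $u$ be the least number of
edges left uncut by a bipartition of the graph. An optimal bipartition gives a
term of $Z$ that is at least $2^{-5r/2}\lambda^{-u}$.

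Now consider any term of $Z$, and suppose that $j$ vertices use a monomial other
than $x_1x_2x_3$ or $y_1y_2y_3$. The remaining vertices are divided into two
parts, with at least $u-3j$ uncut edges among them. So the term is at most
$\lambda^{-3j}\lambda^{-(u-3j)}=\lambda^{-u}$. Thus
\[
2^{-5r/2}\lambda^{-u}\le Z\le2^{6r}\lambda^{-u}\,.
\]
An estimate of $Z$ within a factor $2^r$ determines $u$ within
$7r/\log_2\lambda$. For some $\gamma>0$ it is NP-hard to find the maximum cut of
a cubic graph within an additive error $\gamma r$ \cite{AK}. Choose
$\lambda>2^{7/\gamma}$. The resulting network over $\calF$ has $O(r)$ vertices,
and the theorem follows.
\end{proof}

\section{Approximation}\label{sec:alg}

It remains to prove Theorem~\ref{thm:main}(i). We replace the gluing
constraints by penalties, and then optimize over scalings. We recall this plan
from the work of Chen and Liu \cite{CL}; here the analysis rests on
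Theorem~\ref{thm:ineq}. The induction in Lemma~\ref{lem:cap} is that of Gurvits
\cite{Gur}.

Assume $\calC=\langle\calF\rangle$ is matroidal, and fix a rational
$0<\varepsilon<\frac12$. Constants may depend on $\calF$ and $\varepsilon$.
Suppose each member of $\calF$ has at most $\Delta$ points, so that the network
has $m\le\Delta n/2$ edges. Let $F\in\calC$ be the weighted product of its
vertices. We can decide whether $Z=0$ by matroid intersection \cite{Edm}, so
assume $Z>0$ and $m\ge1$. Then $F$ has degree $m$.

For an edge $e$, put $d_e(X)=|X\cap e|-1$. For $h\in\RR^m$, let
\[
w_h(X)=F_X\prod_e\varepsilon^{|d_e(X)|}\exp(h_ed_e(X))\,,\qquad
Z(h)=\sum_Xw_h(X)\,.
\]
Let $\sigma$ be the operator \eqref{eq:six} with
\[
a=\varepsilon\,,\qquad b=\tfrac12(1+\varepsilon^2)\,,\qquad
c=\tfrac12(1-\varepsilon^2)\,.
\]
Since $b^2=a^2+c^2$, it is in $\calC$. Applying $\sigma$ to an edge $e$, and
summing the coefficients of the result, produces exactly the factor
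$\varepsilon^{|d_e|}$.

\begin{lemma}\label{lem:cap}
We have $Z\le\inf_hZ(h)\le(1+2\varepsilon)^mZ$.
\end{lemma}

\begin{proof}
For a set of edges $T$, let $Z_T(h)$ be the part of $Z(h)$ in which $d_e=0$ for
all $e\in T$. If $T$ consists of all edges this is $Z$, which gives the first
inequality. For $e\notin T$, glue the edges of $T$ in $F$, and scale and apply
$\sigma$ on all remaining edges except $e$. Let $a_0,a_1,a_2$ be the numbers of
Theorem~\ref{thm:ineq}(i) for this tensor, with $A=e$. Then
\[
Z_T(h)=a_1+\varepsilon\big(a_0\exp(-h_e)+a_2\exp(h_e)\big)\,,\qquad
Z_{T+e}(h)=a_1\,.
\]
The infimum of the first expression over $h_e$ is
$a_1+2\varepsilon\sqrt{a_0a_2}\le(1+2\varepsilon)a_1$. Hence
$\inf Z_T\le(1+2\varepsilon)\inf Z_{T+e}$, and we add the edges one at a time.
\end{proof}

Let $R$ bound the ratio of any two non-zero values of $w_0$, and let $\Gamma$ be
an integer with $\exp(\Gamma)\ge4^mR/\varepsilon$. We can choose $\Gamma$
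polynomial in the length of the input. Put $\Omega=[0,m\Gamma]^m$.

\begin{lemma}\label{lem:box}
We have $\min_{h\in\Omega}Z(h)\le(1-\varepsilon)^{-m}\inf_hZ(h)$.
\end{lemma}

\begin{proof}
Suppose two consecutive values among the $h_e$ differ by more than $\Gamma$. Let
$U$ be the set of edges above this gap, and let $h'=h-t1_U$, with $t>0$ chosen so
that the gap becomes $\Gamma$. Put $D=\sum_{e\in U}d_e$, and let $D^*$ be its
maximum on the support of $F$. Since $Z>0$, we have $D^*\ge0$.

The support of $F$ is a matroid. So if $X$ is a basis with $D(X)<D^*$, a single
exchange increases $D$. This exchange multiplies $w_{h'}$ by at least
$\exp(\Gamma)/R$, and hence $w_{h'}(X)\le\varepsilon4^{-m}Z(h')$. Summing over
these $X$ gives
\[
(1-\varepsilon)Z(h')\le\sum_{D(X)=D^*}w_{h'}(X)\le Z(h)\,.
\]
After fewer than $m$ such steps, every gap is at most $\Gamma$. Since
$\sum_ed_e=0$ on the support, we can then add a constant to all coordinates to
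move into $\Omega$, without changing $Z(h)$.
\end{proof}

Some states of a vertex may have very small weight. We discard them in a way
that stays inside $\calC$. Given a face $Q_v$ of the polytope of each vertex $v$,
let $Z^Q(h)$ be the part of $Z(h)$ in which every vertex uses a basis in its
face.

\begin{lemma}\label{lem:round}
Given a rational $h\in\Omega$, we can find faces $Q_v$ in polynomial time such
that:
\begin{enumerate}[(a)]
\item $Z(h)\le(1+\varepsilon)^nZ^Q(h)$;
\item changing the basis at one vertex $v$, within $Q_v$, changes $w_h$ by at
most a constant factor.
\end{enumerate}
\end{lemma}

\begin{proof}
The weights of the network and $h$ multiply a basis $Y$ at $v$ by
$\exp\theta(Y)$, for an affine function $\theta$. Let
$s(Y)=\max\theta-\theta(Y)\ge0$, the maximum being over the bases at $v$. Let
$\kappa$ bound the ratio of non-zero coefficients in $\calF$, and choose a
constant $K\ge0$ with $2^\Delta\kappa\varepsilon^{-\Delta}\exp(-K)\le\varepsilon$.
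Compute a set $T_v$ of bases that includes all those with $s\le K$ and none with
$s>K+1$. Let $Q_v$ be the smallest face containing $T_v$.

Fix the bases at all other vertices. The bases at $v$ outside $Q_v$ then have
total weight at most $\varepsilon$ times that of a basis with $s=0$. Restricting
one vertex at a time gives (a).

The barycentre of $T_v$ is in the relative interior of $Q_v$. So for any basis
$Y$ in $Q_v$, it can be written as $\lambda1_Y+(1-\lambda)y$ with $y\in Q_v$ and
$\lambda>0$. There are only finitely many possibilities for $T_v$ and $Y$, so we
may take $\lambda$ to be a constant. Since $s$ is affine and non-negative,
$s(Y)\le(K+1)/\lambda$. This gives (b).
\end{proof}

\begin{lemma}\label{lem:sample}
For $h$ and $Q$ as in Lemma~\ref{lem:round}, the value and gradient of
$\log Z^Q$ at $h$ can be estimated within $\delta$, with failure probability at
most $\delta$, in time polynomial in the input length and $1/\delta$.
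\end{lemma}

\begin{proof}
Choose $X$ with probability proportional to its term in $Z^Q(h)$, and write
$x=1_X$. Let $\nu$ be this distribution, or any distribution obtained from it by
conditioning on the values of some coordinates $x_i$. By Example~\ref{ex:face},
$\nu(X)$ is proportional to $F'_X\prod_e\varepsilon^{|d_e(X)|}$ for some
$F'\in\calC$.

Apply $\sigma$ to every edge of $F'$, and let $y$ be the indicator vector of a
random term of the result. This couples $y$ with $x\sim\nu$. By \eqref{eq:six},
$\mathbb E[y\mid x]=Mx$, where $M$ is block diagonal with blocks
$\left(\begin{smallmatrix}b&c\\c&b\end{smallmatrix}\right)$. The eigenvalues of
$M$ are $1$ and $\varepsilon^2$. By Theorem~\ref{thm:ineq}(ii),
\[
\Var(u\cdot x)\le\Var(M^{-1}u\cdot y)\le2\varepsilon^{-4}\|u\|^2\,.
\]
The support of $\nu$ is a product over the vertices. So by
Lemma~\ref{lem:round}(b), each $x_i$ is either constant or has variance bounded
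below by a positive constant. Thus there is a constant $C$ such that, for all
these conditional distributions,
\begin{equation}\label{eq:si}
\Var(u\cdot x)\le C\sum_iu_i^2\Var(x_i)\,.
\end{equation}

This is spectral independence in the sense of \cite{ALO}, and we recall the
standard argument that it gives a sampler. Let $g$ be any function, and put
$u_i=\Cov(g,x_i)/\Var(x_i)$, or $u_i=0$ if $x_i$ is constant. Conditioning on
$x_i$ reduces the variance of $g$, on average, by $u_i^2\Var(x_i)$. By
Cauchy--Schwarz and \eqref{eq:si},
\[
\sum_iu_i^2\Var(x_i)=\Cov(g,u\cdot x)
\le\Big(C\Var(g)\sum_iu_i^2\Var(x_i)\Big)^{1/2},
\]
so the sum is at most $C\Var(g)$. Hence, when $j$ coordinates remain,
conditioning on a uniformly random one retains on average at least a fraction
$1-C/j$ of the variance.

Let $k=\lceil2C\rceil$. Consider the Markov chain that resamples a uniformly
random set of $k$ coordinates, given the others. (If fewer remain, sample
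directly.) Its Dirichlet form is the expected variance of $g$ given all but these
$k$ coordinates. Its spectral gap is therefore at least
\[
\prod_{j=k+1}^{2m}(1-C/j)\ge(2m)^{-2C}\,.
\]
The chain is an average of orthogonal projections, a step takes polynomial time,
and every state has probability at least $\exp(-O(n))$. So we can sample from
each $\nu$, to any inverse polynomial accuracy, in polynomial time. Real numbers
need only be computed to polynomially many bits.

The gradient of $\log Z^Q$ is the mean of the vector $(d_e)$, which we estimate
by averaging. To estimate $Z^Q(h)$, we use the reduction of \cite{JVV}: condition
on a likely value of each coordinate in turn, and divide the weight of the final
state by the product of the estimated conditional probabilities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
At any rational $h\in\Omega$, Lemmas~\ref{lem:round} and~\ref{lem:sample} give,
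with high probability, a number $v$ and a vector $g\in[-1,1]^m$ such that
\begin{align}
\log Z(h)&\le v+\varepsilon(n+1)\,,\label{eq:up}\\
\log Z(h')&\ge v+g\cdot(h'-h)-2\varepsilon\qquad\text{for all }h'\in\Omega\,.
\label{eq:low}
\end{align}
Here $v$ and $g$ estimate the value and gradient of $\log Z^Q$ at $h$. The second
inequality holds because $\log Z^Q$ is convex, $Z^Q\le Z(\cdot)$ everywhere, and
$\Omega$ has polynomial diameter.

Start at $h_1=0$. Let $v_t,g_t$ be the estimates at $h_t$, and let $h_{t+1}$ be
the nearest point of $\Omega$ to $h_t-\eta g_t$, where $\eta=\varepsilon/m$. Let
$h^*$ minimize $Z(h)$ on $\Omega$. Then
\[
\|h_{t+1}-h^*\|^2\le\|h_t-h^*\|^2-2\eta\,g_t\cdot(h_t-h^*)+\eta^2m\,.
\]
Since $\|h_1-h^*\|^2\le m^3\Gamma^2$, some $t\le\lceil m^4\Gamma^2/\varepsilon^2\rceil$
has $g_t\cdot(h_t-h^*)\le\varepsilon$. For this $t$, \eqref{eq:low} gives
$v_t\le\log Z(h^*)+3\varepsilon$.

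Run this many steps, with the accuracy in Lemma~\ref{lem:sample} chosen so that
all estimates are correct with probability at least $3/4$. Let $v$ be the least
$v_t$. By \eqref{eq:up} and Lemmas~\ref{lem:cap} and~\ref{lem:box},
\[
\log Z-\varepsilon(n+1)\ \le\ v\ \le\
\log Z+m\log\frac{1+2\varepsilon}{1-\varepsilon}+3\varepsilon\,.
\]
The error is at most $\varepsilon n$ times a number depending only on $\Delta$.
Replacing $\varepsilon$ by a small enough multiple of itself, $\exp(v)$ is the
required approximation.
\end{proof}

\end{document}
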